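\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{op}[thm]{Question}
\newtheorem*{asm*}{Assumption}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\rs}{\rho_*}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Var}{Var}

\title{Cutoff for the one-dimensional stochastic sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the driven-dissipative stochastic sandpile, or abelian Manna model, on an interval of $n$ sites. At each step a particle is added at a uniformly chosen site and the pile is stabilized. The mixing time of this chain was recently shown to be of order $n$, and cutoff was conjectured. We prove the conjecture: the mixing time is $(\rs+o(1))n$, where $\rs$ is the limiting density of the stationary state.

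Cutoff persists when particles are added according to any continuous positive density, and when the chain starts from a product configuration with any continuous profile. In each case its location is given by an explicit formula involving $\rs$ and the Green function of the interval. The proof treats the sandpile as a system with periodic instruction stacks, and uses the branching-like processes developed for excited random walks with Markovian cookie stacks.
\end{abstract}

\maketitle

\section{Introduction}

The stochastic sandpile is the abelian version \cite{Dhar} of Manna's model \cite{Manna} of self-organized criticality. A site carrying at least two particles topples by sending two of them to independently chosen neighbors. In the driven-dissipative setting, particles are added one at a time to a finite region and are lost at its boundary. The system is expected to reach a critical state which retains no trace of how it was prepared. This paper determines how many particles are needed for that loss of memory.

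For the related activated random walk (ARW) the question has been answered on an interval. Levine and Liang \cite{LL} gave an exact sampling algorithm and mixing bounds, and Bristiel and Salez \cite{BS} studied the separation distance. Hoffman, Johnson and Junge \cite{HJJ} identified the stationary density; see \cite{For} for a second proof. Hoffman, Johnson, Junge and Meisel \cite{HJJM} then proved total variation cutoff under uniform or central driving, by showing that ARW is mixed as soon as every site is likely to have been active. Finer properties of the stationary state appear in \cite{JJM}.

The stochastic sandpile has been harder to analyze, because particles leave a site in pairs. Nontrivial bounds on its infinite-volume threshold were obtained in \cite{RS,PR,HHRR,CFT}, and exact sampling is studied in \cite{CF}. The recent preprint \cite{Lin} proves that the chain on an interval mixes in linear time, and conjectures that it has cutoff \cite[Conjecture 5.4]{Lin}. The criterion of \cite{HJJM} does not carry over. For instance, on $\{1,\dots,n\}$ with $n$ odd, the sum of the particle positions is conserved modulo $2$, however often the sites topple. We prove the conjecture and locate the cutoff, for a whole class of drivings and initial states.

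\subsection{Description of the model}

Let $V=\{1,\dots,n\}$. A configuration is a function $\eta:V\to\Z_+=\{0,1,\dots\}$. We write $\eta(I)=\sum_{x\in I}\eta(x)$ and $|\eta|=\eta(V)$. A site $x$ with $\eta(x)\ge2$ may topple. Two particles then leave $x$, and each independently jumps to $x-1$ or $x+1$ with probability $1/2$. Particles reaching $0$ or $n+1$ are removed. Toppling until no site has two particles gives the \emph{stabilization} of $\eta$, a random element of $\{0,1\}^V$.

\begin{asm*}[Driving]
Let $f:[0,1]\to(0,\infty)$ be a continuous probability density. The sites $Y_1,Y_2,\dots$ at which particles are added are i.i.d.\ with law $p_n(x)=\int_{(x-1)/n}^{x/n}f(y)\,dy$. The driving is \emph{uniform} if $f\equiv1$.
\end{asm*}

The $t$-th step of the chain adds a particle at $Y_t$ and stabilizes. Let $P_n$ be the transition matrix and $\pi_n$ a stationary distribution. (Its uniqueness for large $n$ follows from our proof.) With $\|\cdot\|$ denoting total variation distance, set
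\[
d_n(t)=\max_{\sigma\in\{0,1\}^V}\|P_n^t(\sigma,\cdot)-\pi_n\|,\qquad
\tmix^{(n)}(\e)=\min\{t:\ d_n(t)\le\e\}.
\]

\subsection{Main results}

The results involve one constant $\rs\in[3/4,1]$, defined in \eqref{eq:rho} below.

\begin{thm}\label{th:main}
Under uniform driving,
\[
\lim_{n\to\infty}\frac{\tmix^{(n)}(\e)}{n}=\rs\qquad\text{for every }\e\in(0,1).
\]
Moreover, if $h$ has law $\pi_n$, then $n^{-1}\max_I\big|h(I)-\rs|I|\big|\to0$ in probability, where $I$ ranges over the intervals of $V$.
\end{thm}

The second assertion is a counterpart of the ARW result of \cite{HJJ}. It enters the proof of the first and explains the constant. It is clear that mixing from the empty state takes at least as many steps as there are particles in a typical stationary state. The content of the theorem is that $o(n)$ further steps suffice, from every initial state.

For other drivings, counting particles no longer gives the right answer. For a continuous function $\psi$ on $[0,1]$ let
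\[
G\psi(y)=\int_0^1(y\wedge z)(1-y\vee z)\,\psi(z)\,dz,
\]
so that $(G\psi)''=-\psi$ and $G\psi(0)=G\psi(1)=0$. For a continuous $q:[0,1]\to[0,1]$ define
\begin{equation}\label{eq:tau}
\tau(f,q)=0\vee\sup_{0<y<1}\frac{G(\rs-q)(y)}{Gf(y)} .
\end{equation}
This is finite since $\min f>0$. Note that $\tau(1,0)=\rs$.

\begin{thm}\label{th:gen}
Let the driving have density $f$.
\begin{enumerate}
\item[(a)] For every $\e\in(0,1)$, $\tmix^{(n)}(\e)/n\to\tau(f,0)$.
\item[(b)] Let $\sigma_n\in\{0,1\}^V$ have independent coordinates with $\P(\sigma_n(x)=1)=q(x/(n+1))$. Then for $s>0$, in probability,
\[
\big\|P_n^{\lfloor sn\rfloor}(\sigma_n,\cdot)-\pi_n\big\|\longrightarrow
\begin{cases}1&\text{if } s<\tau(f,q),\\ 0&\text{if } s>\tau(f,q).\end{cases}
\]
\end{enumerate}
\end{thm}

\subsection{An overview of ideas and open questions}

The proof combines three ingredients.

\textit{(1) Periodic stacks and branching-like processes.} Split each toppling into two half-topplings, as in \cite{RS,PR}. A lone particle may then rest at a site exactly when an even number of instructions has been used there. So each site carries a stack of period two.

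Kosygina and Peterson \cite{KP} studied excited random walks whose cookie stacks are finite Markov chains, periodic stacks included. Following a method that goes back to \cite{KKS}, they read edge crossings from one site to the next by counting the successes in a stack before its $\ell$-th failure. This gives a branching-like process (BLP). Their observation in \cite[Section 3.1]{KP} is that the state of the stack \emph{at the $\ell$-th failure} is an aperiodic Markov chain in $\ell$, even when the stack is periodic. Hence a BLP with a large population sees stacks in equilibrium. We apply this idea to the odometer of the sandpile. Wherever the odometer is large, it is a BLP with migration in equilibrium stacks.

\textit{(2) Holding capacity.} In equilibrium stacks, the largest number of particles that an odometer can leave on $n$ sites is superadditive, and $\rs$ is its growth rate. This construction is an adaptation of the layer percolation of \cite{HJJ}. Lemma \ref{lem:window} and Proposition \ref{pr:tail} correspond to their box lemma and their exponential upper bound, and we give short direct proofs.

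Where the odometer is small, the stacks are not in equilibrium and the capacity bound is false: the fully occupied configuration is stable. We rule out such regions by showing that rare tall piles start avalanches of macroscopic size. A related phenomenon for ARW is studied in \cite{Expl}.

\textit{(3) Erasing particles.} Forcing a particle to walk to the boundary before anything else happens is a device from \cite{LL,HJJM}. In the sandpile, the walk changes the parity of the stacks, and the forced moves need not be legal. We show that if the odometer is of macroscopic size, then any $O(n)$ extra particles can nevertheless be erased in this way. We also show that $\e n$ erased particles make the whole vector of parities almost uniform. The initial state is then forgotten.

\medskip
Our method gives neither the value of $\rs$ nor a bound better than $o(n)$ on the cutoff window.

\begin{op}
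Is the cutoff window of order at most $n^{1-c}$ for some $c>0$?
\end{op}

\subsection{Examples}

\begin{ex}[Tilted driving]
Let $f(y)=1+\alpha(2y-1)$ with $|\alpha|<1$. Then $Gf(y)=\frac12y(1-y)\big(1+\frac\alpha3(2y-1)\big)$, and so $\tmix^{(n)}(\e)\sim3\rs n/(3-|\alpha|)$. For $\alpha\ne0$ this exceeds the stationary number of particles by a constant factor.
\end{ex}

\begin{ex}[Homogeneous initial states]
If $f\equiv1$ and $q$ is constant, then $\tau(f,q)=(\rs-q)\vee0$. Also $\tau(f,1)=0$ for every $f$, so the chain started from the full configuration mixes in $o(n)$ steps.
\end{ex}

\subsection{Structure of the paper}

Section \ref{sec:blp} introduces the BLP and deduces the main results from Theorem \ref{th:odo}, which describes the odometer. Section \ref{sec:cap} constructs $\rs$ and proves a tail bound for the holding capacity. Theorem \ref{th:odo} is proved in Section \ref{sec:odo}. Two elementary estimates are deferred to the appendix.

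\section{The associated branching-like process}\label{sec:blp}

\subsection{Half-topplings}

Attach to every $x\in\Z$ an infinite sequence of instructions ``left'' or ``right'', all of them independent and fair. Let $L_x(j)$ and $R_x(j)$ count the two kinds among the first $j$ instructions at $x$. Given a \emph{parity vector} $\theta\in\{0,1\}^V$, extended by zero to $\Z$, define the \emph{marks}
\[
\chi_x(j)=\mathbf 1\{j+\theta_x\text{ is even}\},\qquad j\ge0.
\]
Parity vectors are added modulo $2$.

An \emph{odometer} is a function $v:\Z\to\Z_+$ that vanishes outside $V$. Its \emph{slopes} are the net leftward flows
\[
g_x(v)=L_{x+1}(v(x+1))-R_x(v(x)),\qquad 0\le x\le n.
\]
Executing $v(x)$ instructions at every $x$ turns $\eta$ into
\begin{equation}\label{eq:balance}
\eta^v(x)=\eta(x)+R_{x-1}(v(x-1))+L_{x+1}(v(x+1))-v(x)=\eta(x)+g_x(v)-g_{x-1}(v).
\end{equation}
We call $v$ \emph{stabilizing} if $\eta^v(x)\le\chi_x(v(x))$ for all $x\in V$. Negative values of $\eta^v$ are allowed here. Increasing $v(x)$ by one is a \emph{legal half-toppling} if $x\in V$ and $\eta^v(x)>\chi_x(v(x))$. The following least action principle is standard.

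\begin{lem}\label{lem:lap}
Almost surely there is a smallest stabilizing odometer $u=u^{\eta,\theta}$, and every maximal sequence of legal half-topplings from $v=0$ ends at $u$. The odometer $u$ is nondecreasing in $\eta$, and $\E\sum_xu(x)\le n^2|\eta|$. The configuration $h=\eta^u$ lies in $\{0,1\}^V$, and it is the stabilization of $\eta$ when $\theta=0$.
\end{lem}

\begin{proof}
Suppose that $v$ is stabilizing, $v'\le v$ and $v'(x)=v(x)$. Then $\eta^{v'}(x)\le\eta^v(x)\le\chi_x(v'(x))$. Hence a legal sequence never exceeds $v$.

Now perform legal half-topplings, always at the leftmost possible site. Particle numbers remain nonnegative, and $\sum_xx(n+1-x)\eta^v(x)$ decreases by one in conditional mean at each step. So the expected number of steps is at most $n^2|\eta|$. The procedure ends at a stabilizing odometer, which is the smallest one by the first paragraph.

Monotonicity holds because an odometer that is stabilizing for $\eta$ is stabilizing for any smaller configuration. Finally, when $\theta=0$, a toppling consists of two legal half-topplings.
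\end{proof}

We write $Q(\eta,\theta)$ for the law of $h$, and $\bar Q(\eta)$ for its average over a uniform $\theta\in\{0,1\}^V$. By Lemma \ref{lem:lap},
\begin{equation}\label{eq:abel}
P_n^t(\sigma,\cdot)=\E\,Q\big(\sigma+\delta_{Y_1}+\dots+\delta_{Y_t},\,0\big).
\end{equation}

\subsection{The branching-like process}

Let $t_x(\ell)=\min\{j:L_x(j)=\ell\}$ and $S_x(\ell)=R_x(t_x(\ell))$. Thus $S_x(\ell)$ is the number of right instructions before the $\ell$-th left one. It is a sum of $\ell$ independent geometric variables with mean $1$ and variance $2$. Given integers $\gamma_0,\gamma_1,\dots$, the BLP with \emph{migration} $\gamma$ is
\begin{equation}\label{eq:blp}
Z_1=\gamma_0,\qquad Z_{x+1}=S_x(Z_x)+\gamma_x,
\end{equation}
defined as long as it is nonnegative.

Let $v$ be an odometer and $\ell_x=L_x(v(x))$. Then $\ell_1=g_0(v)$ and $t_x(\ell_x)\le v(x)<t_x(\ell_x+1)$. Therefore
\[
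S_x(\ell_x)+g_x(v)\le\ell_{x+1}\le S_x(\ell_x+1)+g_x(v).
\]
By induction, as long as $Z$ is defined,
\begin{equation}\label{eq:comp}
\begin{aligned}
g_y(v)\ge\gamma_y\ \text{ for all }y<x\quad&\Longrightarrow\quad \ell_x\ge Z_x,\\
g_y(v)<\gamma_y\ \text{ for all }y<x\quad&\Longrightarrow\quad \ell_x<Z_x.
\end{aligned}
\end{equation}
Our migration will be of order $n$, so a law of large numbers is enough. It is proved in the appendix.

\begin{lem}\label{lem:lln}
Fix $A,\delta>0$ and let $n'\le n+1$. Suppose that $m_x=\gamma_0+\dots+\gamma_{x-1}$ satisfies $\delta nx\le m_x\le Anx$ for $1\le x\le n'$. Then, with probability $1-O(n^{-1}\log n)$, the BLP is defined up to $n'$ and $|Z_x-m_x|\le m_x/2$ for all $1\le x\le n'$.
\end{lem}

\subsection{Proofs of the main results}

An \emph{input} with parameters $(f,q,s)$, where $s>0$, is a random configuration $\eta_n$ obtained by adding independent Poisson variables with means $snp_n(x)$ to the configuration $\sigma_n$ of Theorem \ref{th:gen}(b). It is independent of the instructions. We call it \emph{supercritical} if $s>\tau(f,q)$.

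We say that an event depending on $\eta_n$, $\theta$ and the instructions holds \emph{with high probability} (w.h.p.) if
\[
\max_\theta\P(\text{the event fails}\mid\eta_n)\to0\quad\text{in probability.}
\]
The uniformity in $\theta$ is essential. The next theorem is the main estimate of the paper.

\begin{thm}\label{th:odo}
Let $\eta_n$ be a supercritical input, $u=u^{\eta_n,\theta}$ and $h=\eta_n^u$.
\begin{enumerate}
\item[(i)] For each $\delta>0$, w.h.p.\ $\big|h(I)-\rs|I|\big|\le\delta n$ for all intervals $I\subset V$.
\item[(ii)] There is $c_1>0$ such that w.h.p., for all $1\le x\le(n+1)/2$,
\[
L_x(u(x))\ge c_1nx\quad\text{and}\quad R_{n+1-x}(u(n+1-x))\ge c_1nx.
\]
\end{enumerate}
\end{thm}

For a configuration $\xi$, start an independent simple random walk from each particle of $\xi$ and kill it when it leaves $V$. Let $\Phi^\xi(x)$ be the total number of visits to $x$. The following lemma is also proved in the appendix.

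\begin{lem}\label{lem:parity}
Fix $\e>0$. Let $\xi$ consist of $k\ge\e n$ independent particles with law $p_n$. Then the total variation distance between the law of $\Phi^\xi\bmod2$ and the uniform law on $\{0,1\}^V$ tends to zero, uniformly in $k$.
\end{lem}

We postpone the proof of Theorem \ref{th:odo} to Section \ref{sec:odo}, and first use it to erase particles.

\begin{prop}\label{pr:erase}
Let $\eta_n$ be a supercritical input and $A>0$. Then
\[
\max_\theta\ \max_{|\xi|\le An}\big\|Q(\eta_n+\xi,\theta)-\E\,Q(\eta_n,\theta+\Phi^\xi)\big\|\to0\quad\text{in probability,}
\]
where the expectation is over the walks only. In particular, $\max_{|\xi|\le An}\|\bar Q(\eta_n+\xi)-\bar Q(\eta_n)\|\to0$ in probability.
\end{prop}

\begin{proof}
Put $b=\lfloor c_1n/2\rfloor$ and first suppose that $|\xi|<b$. Move the particles of $\xi$ one after another until they leave $V$, using the instructions and ignoring the marks. Let $\varphi$ be the resulting odometer. It has the law of $\Phi^\xi$. Given $\varphi$, the unused instructions are independent and fair.

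Each walk contributes at most one to each slope, so $g_y(\varphi)<b$ for all $y$. Let $Z$ be the BLP with constant migration $b$. By \eqref{eq:comp}, Lemma \ref{lem:lln} and Theorem \ref{th:odo}(ii), w.h.p.
\[
L_x(\varphi(x))<Z_x\le\tfrac32bx\le L_x\big(u^{\eta_n,\theta}(x)\big),\qquad 1\le x\le(n+1)/2.
\]
The reflected argument covers the other half of $V$. The exceptional events do not depend on $\xi$. Hence there are random variables $\beta_n=\beta_n(\eta_n)$, tending to $0$ in probability, such that
\[
\P\big(\varphi\le u^{\eta_n,\theta}\mid\eta_n\big)\ge1-\beta_n\qquad\text{for all $\theta$ and all $|\xi|<b$.}
\]

Let $\xi'$ be any further configuration and $u=u^{\eta_n+\xi'+\xi,\theta}$. Let $u'$ be the smallest stabilizing odometer for $\eta_n+\xi'$, computed with the instructions left unused by $\varphi$ and the parity vector $\theta+\varphi$. Then $\varphi+u'$ is stabilizing for the original system, so $u\le\varphi+u'$. Suppose that $\varphi\le u^{\eta_n,\theta}$. By monotonicity $u-\varphi$ is nonnegative. It is stabilizing for the shifted system, so $u-\varphi\ge u'$. Thus $u=\varphi+u'$, and the two systems have the same final configuration. This proves
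\[
\big\|Q(\eta_n+\xi'+\xi,\theta)-\E\,Q(\eta_n+\xi',\theta+\Phi^\xi)\big\|\le\beta_n .
\]

A configuration with at most $An$ particles splits into a bounded number of batches of size less than $b$. The last bound is uniform in $\theta$ and $\xi'$, so we may erase the batches one at a time. This gives the first claim. The second follows because adding an independent vector preserves the uniform law on $\{0,1\}^V$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:gen}]
\emph{Upper bounds.} Let $\tau(f,q)<s'<s$ and $t=\lfloor sn\rfloor$. Let $K$ be an independent Poisson variable with mean $s'n$. Then $\eta_n=\sigma_n+\sum_{i\le K}\delta_{Y_i}$ is a supercritical input with parameters $(f,q,s')$. With probability tending to one, $t-K\ge(s-s')n/2$. Given $(\sigma_n,K,\eta_n)$, the configuration $\xi=\sum_{K<i\le t}\delta_{Y_i}$ consists of independent particles with law $p_n$.

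Let $\sigma\in\{0,1\}^V$. Given $(\sigma_n,K,\eta_n)$, the stabilization of $\sigma+\eta_n+\xi$ has law $\E\,Q(\eta_n+\sigma+\xi,0)$, the average being over $\xi$. By Proposition \ref{pr:erase}, this is close to $\E\,Q(\eta_n,\Phi^\sigma+\Phi^\xi)$, where the two families of walks are independent. By Lemma \ref{lem:parity}, the latter is close to $\bar Q(\eta_n)$. Both errors tend to zero in probability, uniformly in $\sigma$.

First take $q\equiv0$, so that $\sigma_n=0$. By \eqref{eq:abel},
\[
\max_\sigma\big\|P_n^t(\sigma,\cdot)-\E\,\bar Q(\eta_n)\big\|\to0.
\]
Averaging over $\sigma$ with law $\pi_n$ gives
\begin{equation}\label{eq:pi}
\|\pi_n-\E\,\bar Q(\eta_n)\|\to0 .
\end{equation}
Therefore $d_n(\lfloor sn\rfloor)\to0$ for $s>\tau(f,0)$. In particular $P_n^t$ is a strict contraction in total variation for large $n$, so $\pi_n$ is unique. Theorem \ref{th:odo}(i) and \eqref{eq:pi} also give the density assertion of Theorem \ref{th:main}, for every $f$.

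For general $q$, take $\sigma=0$. Let $\eta_n'$ be an independent supercritical input with $q\equiv0$. By Proposition \ref{pr:erase}, $\bar Q(\eta_n+\eta'_n)$ is close in probability to both $\bar Q(\eta_n)$ and $\bar Q(\eta'_n)$. Average over $\eta_n'$ and apply \eqref{eq:pi} to $\eta'_n$. We get $\|\bar Q(\eta_n)-\pi_n\|\to0$ in probability, which proves Theorem \ref{th:gen}(b) for $s>\tau(f,q)$.

\emph{Lower bounds.} Let $0<s<\tau(f,q)$ and $t=\lfloor sn\rfloor$. Choose $y\in(0,1)$ with $G(q+sf)(y)<\rs G1(y)$. Put $z=\lfloor yn\rfloor$ and
\[
H(x)=\frac{(x\wedge z)(n+1-x\vee z)}{n+1},\qquad W(\eta)=n^{-2}\sum_{x\in V}H(x)\eta(x).
\]
Under $\pi_n$, the density assertion and summation by parts show that $W\to\rs G1(y)$ in probability. By the law of large numbers, $W(\sigma_n+\sum_{i\le t}\delta_{Y_i})\to G(q+sf)(y)$ in probability.

The function $H$ is concave and $1$-Lipschitz, and it vanishes at $0$ and $n+1$. So $n^2W$ is a supermartingale during the stabilization, and the increments of its martingale part have conditional variance at most one. The expected number of steps is $O(n^3)$ by Lemma \ref{lem:lap}. Hence stabilization increases $W$ by at most $O(n^{-1/2})$ in probability.

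Thus $W$ separates $P_n^t(\sigma_n,\cdot)$ from $\pi_n$, which completes the proof of Theorem \ref{th:gen}(b). The case $q\equiv0$ gives $d_n(\lfloor sn\rfloor)\to1$ for $s<\tau(f,0)$. As $d_n$ is nonincreasing, Theorem \ref{th:gen}(a) and Theorem \ref{th:main} follow.
\end{proof}

\section{The holding capacity of equilibrium stacks}\label{sec:cap}

\subsection{Equilibrium stacks}

A \emph{two-sided stack} is a triple $(L,R,\chi)$ of functions on $\Z$. Here $L$ and $R$ are nondecreasing and onto $\Z$, they satisfy $L(j)+R(j)=j$, and $\chi$ takes values in $\{0,1\}$. The $\ell$-th \emph{block} is $\{j:L(j)=\ell\}$, and $t(\ell)$ is its first element. The stack \emph{rooted at $\ell$} is
\[
j\mapsto\big(L(t(\ell)+j)-\ell,\ R(t(\ell)+j)-R(t(\ell)),\ \chi(t(\ell)+j)\big).
\]

A random stack is \emph{standard} if $t(0)=0$, its block lengths are independent and equal to $k\ge1$ with probability $2^{-k}$, and $\chi(j)=\mathbf 1\{j+\Theta\text{ is even}\}$ for an independent fair bit $\Theta$. A random stack is \emph{in equilibrium} if its version rooted at $0$ is standard. Its version rooted at any fixed $\ell$ is then standard too, because $t(\ell)-t(0)+\Theta$ is, modulo $2$, a fair bit independent of the block lengths.

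We refer to the stacks of Section \ref{sec:blp} as the \emph{real} ones. The next lemma is the forgetting property of \cite[Section 3.1]{KP} for period two, stated as a coupling.

\begin{lem}\label{lem:couple}
For each $\theta$, the real stacks can be coupled with equilibrium stacks, independently over $x\in\Z$, so that at $x$ the two agree at all positions $j\ge T_x$. Here $T_x$ is the first position of a block, and $\P(T_x>k)\le Ce^{-ck}$ with absolute constants $C,c>0$.
\end{lem}

\begin{proof}
The blocks $\ell\ge0$ of a real stack have independent lengths with the law above. The mark $\chi(t(\ell))$ is a Markov chain in $\ell$. It flips when a block has odd length, which has probability $2/3$.

Take an independent standard stack, and let $N$ be the first $\ell\ge0$ at which the two chains agree. When they disagree, they agree at the next step with probability $4/9$. So $N$ has an exponential tail, and so does the position $T=t(N)$ in the real stack. Replace the lengths of the blocks $N,N+1,\dots$ of the standard stack by those of the real stack. By the strong Markov property it remains standard. Finally, shift its positions and its function $R$ by the same integer, so that its block $N$ starts at $T$. This does not change its version rooted at $0$.
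\end{proof}

For the rest of this section, the stacks at different sites are independent and in equilibrium.

\subsection{Paths and their gains}

Let $\eta:\Z\to\Z_+$ be deterministic. An \emph{$\eta$-path} on $(a,b]$ consists of integers $r_x,g_x$ for $a\le x\le b$ and $v_x$ for $a<x\le b$, such that
\begin{equation}\label{eq:path}
L_x(v_x)=r_{x-1}+g_{x-1},\qquad r_x=R_x(v_x),\qquad g_x\le g_{x-1}+\chi_x(v_x)-\eta(x)
\end{equation}
for $a<x\le b$. We call the $g_x$ its slopes. The path is \emph{from $(r,g)$} if $r_a=r$ and $g_a\le g$. Its \emph{gain} is then $g_b-g+\eta((a,b])$. Let $X_{a,b}(r,g,\eta)$ be the maximal gain of such a path.

The \emph{plain} path from $(r,g)$ is given by $g_x=g-\eta((a,x])$ and $v_x=t_x(r_{x-1}+g_{x-1})$. Its gain is zero, so $0\le X_{a,b}\le b-a$. We write $X_k$ for $X_{0,k}(0,0,0)$ computed in standard stacks.

\begin{lem}\label{lem:inv}
Root the stack at each $x\in(a,b]$ at the block visited by the plain $\eta$-path from $(r,g)$. The rooted stacks are independent and standard. Subtracting the plain path is a bijection from all $\eta$-paths onto all $0$-paths in the rooted stacks. In particular, $X_{a,b}(r,g,\eta)$ has the law of $X_{b-a}$.
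\end{lem}

\begin{proof}
The block visited at $x$ is determined by the stacks to the left of $x$. Given those stacks, the rooted stack at $x$ is therefore standard. The bijection is immediate from \eqref{eq:path}.
\end{proof}

Consider two plain $0$-paths on $(0,k]$, from $(r,g)$ and from $(r+D_0,g+B)$, where $D_0,B\ge0$. By Lemma \ref{lem:inv}, the difference $D_x$ of their $r$-coordinates is a critical BLP. Given the past, $D_x$ is a sum of $D_{x-1}+B$ independent geometric variables with mean $1$ and variance $2$. Hence
\begin{equation}\label{eq:mom}
\E D_k=D_0+kB,\qquad \Var D_k\le2k\,\E D_k .
\end{equation}

A path on $(0,m]$ with maximal gain can be continued by a path with maximal gain from its endpoint $(r_m,g_m)$. The second path may lower $g_m$, which preserves \eqref{eq:path}. We break ties by a fixed rule. By Lemma \ref{lem:inv}, $X_{m+k}$ is at least $X_m$ plus an independent copy of $X_k$. So we may define
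\begin{equation}\label{eq:rho}
\rs=\lim_{k\to\infty}\frac{\E X_k}{k}=\sup_{k\ge1}\frac{\E X_k}{k}.
\end{equation}
A block contains no marked position only if it has length one and that position is unmarked. Thus $\E X_1=3/4$, and $\rs\in[3/4,1]$.

Repeating the continuation on $(0,k],(k,2k],\dots$ gives the \emph{$k$-greedy} $\eta$-path from $(r,g)$. Its successive gains are independent copies of $X_k$. Let $\Gamma_i$ be the sum of the first $i$ of them. Each gain is nonnegative and each site contributes at most one to it. So the slopes of the greedy path satisfy
\begin{equation}\label{eq:greedy}
g_x\ge g+\Gamma_{\lfloor x/k\rfloor}-k-\eta((0,x]),\qquad x\ge0.
\end{equation}
Applying the law of large numbers to $\Gamma_i$ for large $k$, we get $\liminf X_m/m\ge\rs$ almost surely. Since $\E X_m\le\rs m$, it follows that $X_m/m\to\rs$ in probability.

\subsection{The upper tail}

The starting point of the true odometer is not known in advance, so we need a bound that is strong enough for a union over starting points. In this subsection $\eta=0$. Let
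\[
X_k^*(w)=\max_{0\le r\le w}X_{0,k}(r,0,0).
\]
By Lemma \ref{lem:inv}, the law of this maximum does not change if we translate the interval of starting values, the initial slope or the sites.

\begin{lem}\label{lem:window}
For every $\e>0$, $\P\big(X_k^*(k^2)>(\rs+\e)k\big)\to0$ as $k\to\infty$.
\end{lem}

\begin{proof}
Let $\delta=\e/3$ and $b=\lceil\delta k\rceil$. Use the superscripts $+$ and $-$ for the plain paths from $(0,0)$ and $(0,-b)$. We claim that for every $x\ge0$ and every $r\in[r_x^-,r_x^+]$, some path from $(0,0)$ has $(r_x,g_x)=(r,-b)$.

This is clear for $x=0$. Suppose that it holds for $x-1$. Then every integer in $[r^-_{x-1}-b,\,r^+_{x-1}]$ equals $r_{x-1}+g_{x-1}$ for some path from $(0,0)$ with $g_{x-1}\ge-b$. Indeed, the values up to $r_{x-1}^+-b$ are given by the induction hypothesis, and the others by lowering the last slope of the $+$ path. So $v_x$ can be any position in $[v_x^-,v_x^+]$, and we may take $g_x=-b$. Since $R_x$ maps these positions onto $[r_x^-,r_x^+]$, the claim follows.

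By \eqref{eq:mom} and Chebyshev's inequality, $r_b^+-r_b^-\ge b^2/2$ with probability at least $1-8/b$. On this event, the claim shows that $X_{b+k}+b$ is at least a copy of $X_k^*(b^2/2)$. Therefore
\[
\P\big(X_k^*(b^2/2)>(\rs+3\delta)k\big)\le\frac8b+\P\big(X_{b+k}>(\rs+3\delta)k-b\big).
\]
The right side tends to zero, because $X_{b+k}/k\to\rs(1+\delta)\le\rs+\delta$ in probability. Finally, $[0,k^2]$ is covered by a bounded number of translates of $[0,b^2/2]$.
\end{proof}

\begin{prop}\label{pr:tail}
For every $\e>0$ there are $C,c>0$ such that $\P(X_m\ge(\rs+\e)m)\le Ce^{-cm}$ for all $m\ge1$.
\end{prop}

\begin{proof}
We dominate all paths by a branching random walk of cells. Let $\e<1$ and $k\ge1/\e$, and put $d=\lceil\e k\rceil$. A \emph{cell} of slope $g$ is a set $\{(r,g):r'\le r\le r'+k^2\}$. The root is the cell with $r'=g=0$.

For $j\in\Z$, consider the paths on $(0,k]$ from points of the root that have $(j-1)d<g_k\le jd$. Cover their values of $r_k$ by a minimal number $N_j$ of cells of slope $jd$. These cells, over all $j$, are the children of the root. The children of a cell in generation $i$ are defined in the same way, using the sites $(ik,(i+1)k]$ and measuring slopes relative to that cell. By induction, every path from $(0,0)$ has $g_{ik}$ at most the slope of some cell in generation $i$. By Lemma \ref{lem:inv}, for $\beta\ge1$,
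\begin{equation}\label{eq:brw}
\E\,e^{\beta X_{ik}/k}\le\Lambda^i,\qquad\text{where }\Lambda=\E\sum_jN_je^{\beta jd/k}.
\end{equation}

If $N_j\ne0$, then $(j-1)d<X_k^*(k^2)\le k$. All slopes of a path counted for the index $j$ lie in $[(j-1)d-k,\,k]$. As in \eqref{eq:comp}, its value of $r_k$ lies between those of the plain paths from $(0,(j-1)d-k)$ and from $(k^2,k+1)$. So \eqref{eq:mom} gives $(\E N_j^2)^{1/2}\le C(1+|j|)$, with $C$ absolute.

The terms with $j\le0$ contribute at most $\sum_{j\le0}C(1+|j|)e^{-\e|j|}$ to $\Lambda$. At most $1+1/\e$ indices $j\ge1$ can have $N_j\ne0$. These satisfy $jd/k\le2$, and they satisfy $jd/k\le\rs+3\e$ when $X_k^*(k^2)\le(\rs+\e)k$. By the Cauchy--Schwarz inequality,
\[
\Lambda\le C_\e\Big(e^{\beta(\rs+3\e)}+e^{2\beta}\,\P\big(X_k^*(k^2)>(\rs+\e)k\big)^{1/2}\Big),
\]
where $C_\e$ depends on neither $k$ nor $\beta$.

Choose $\beta$ with $e^{\beta\e}\ge2C_\e$. Then use Lemma \ref{lem:window} to choose $k$ so that $\Lambda\le e^{\beta(\rs+4\e)}$. Now \eqref{eq:brw} gives $\P(X_{ik}\ge(\rs+5\e)ik)\le e^{-\beta\e i}$. Since $X_m\le X_{k\lfloor m/k\rfloor}+k$ and $\e$ is arbitrary, the proposition follows.
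\end{proof}

\section{Proof of Theorem \ref{th:odo}}\label{sec:odo}

Let $\eta=\eta_n$ be a supercritical input, extended by zero outside $V$. We condition on $\eta$ and couple the stacks as in Lemma \ref{lem:couple}. Paths and the variables $X_{a,b}$ refer to the equilibrium stacks, while $u$, $h$ and the BLP \eqref{eq:blp} refer to the real ones. All estimates are uniform in $\theta$.

Put $\psi=q+sf$ and $w=G(\psi-\rs)$. By \eqref{eq:tau}, $w\ge(s-\tau(f,q))Gf$. Hence, for some $c_0>0$,
\begin{equation}\label{eq:w}
w\ge0\ \text{ on }[0,1],\qquad w(y)\ge c_0y\ \text{ on }[0,2/3],\qquad w'(y)=w'(0)-\int_0^y(\psi-\rs).
\end{equation}
Since $w'$ is Lipschitz, $\sum_{y<x}nw'(y/n)=n^2w(x/n)+O(x)$ for $x\le n$. By the law of large numbers,
\begin{equation}\label{eq:eta}
\frac1n\max_{0\le x\le n}\Big|\eta((0,x])-n\int_0^{x/n}\psi\Big|\to0\quad\text{in probability.}
\end{equation}
By Lemmas \ref{lem:lap} and \ref{lem:couple}, w.h.p.
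\begin{equation}\label{eq:good}
\max_{x\in V}T_x\le\log^2n\qquad\text{and}\qquad\max_{x\in V}u(x)\le n^4 .
\end{equation}

\subsection{An upper bound on the density}

Call $x\in V$ \emph{low} if $u(x)<T_x$. Suppose that $(a,b]\subset V$ contains no low site. By \eqref{eq:balance}, the restriction of $u$ to $(a,b]$ is then an $\eta$-path from $(R_a(u(a)),g_a(u))$, with gain $h((a,b])$.

Fix $\e>0$. Apply Lemma \ref{lem:inv}, Proposition \ref{pr:tail} and a union bound over the intervals of length at least $\sqrt n$ and the starting points with $|r|,|g|\le n^4$. Together with \eqref{eq:good}, this shows that w.h.p.
\begin{equation}\label{eq:nolow}
h(I)\le(\rs+\e)|I|+\sqrt n\qquad\text{for all intervals $I\subset V$ without low sites.}
\end{equation}

It remains to control the low sites. The next lemma says that a tall pile in a dense region is unlikely to be enclosed by them.

\begin{lem}\label{lem:seed}
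Fix $\e>0$. Let $J\subset V$ be an interval containing $[z-m,z+m]$. Suppose that $\eta(z)\ge M$ and that
\[
\eta((a,b))\ge(\rs+2\e)(b-a)\qquad\text{for all }a,b\in J\text{ with }a<z-m,\ b>z+m.
\]
Then the conditional probability that there are low sites $a,b\in J$ with $a\le z\le b$ is at most $Ce^{-cm}+\alpha(m,M)$. Here $C,c>0$ depend only on $\e$, and $\alpha(m,M)\to0$ as $M\to\infty$ for fixed $m$.
\end{lem}

\begin{proof}
Since $h\le1$, \eqref{eq:balance} gives $u(z)\ge M-1$ and, for $x\in V$,
\begin{equation}\label{eq:nbr}
u(x)\ge R_{x-1}(u(x-1))-1,\qquad u(x)\ge L_{x+1}(u(x+1))-1.
\end{equation}
Iterating \eqref{eq:nbr} bounds $u$ from below on $[z-m,z+m]$ by quantities that depend only on $M$ and the instructions. These tend to infinity almost surely as $M\to\infty$. The tails of the $T_x$ are uniformly bounded. So $[z-m,z+m]$ contains no low site, except on an event of probability at most some $\alpha(m,M)$ as in the statement.

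Off this event, suppose that $J$ has low sites on both sides of $z$. Let $a<z-m$ and $b>z+m$ be the nearest ones. By \eqref{eq:nbr},
\[
0\le R_a(u(a))\le T_a,\qquad g_a(u)\le u(a)+1\le T_a,\qquad g_{b-1}(u)\ge-u(b)-1\ge-T_b .
\]
Put $g=\lfloor\e(b-a)/2\rfloor$. Either $T_a\vee T_b>g$, or the restriction of $u$ to $(a,b-1]$ shows that for some $0\le r\le g$,
\[
X_{a,b-1}(r,g,\eta)\ge\eta((a,b))-2g\ge(\rs+\e)(b-a).
\]
For fixed $a$ and $b$, these alternatives have total probability at most $C(b-a)e^{-c(b-a)}$, by Lemmas \ref{lem:couple} and \ref{lem:inv} and Proposition \ref{pr:tail}. Summing over $a<z-m$ and $b>z+m$ completes the proof.
\end{proof}

\begin{prop}\label{pr:upper}
For each $\delta>0$, w.h.p.\ $h(I)\le\rs|I|+\delta n$ for all intervals $I\subset V$.
\end{prop}

\begin{proof}
Fix $\e>0$. Divide $[0,1]$ into finitely many intervals of length at most $\e$, on each of which the oscillations of $q$ and $sf$ sum to at most $\e$. Let $\Delta$ be one of them, and let $J$ be the set of $x\in V$ with $[(x-1)/n,x/n]\subset\Delta$. It suffices to prove that w.h.p.
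\begin{equation}\label{eq:cell}
h(J)\le(\rs+5\e)|J|.
\end{equation}
Indeed, any interval $I$ is a union of such sets $J$ and at most $2\e n+O(1)$ other sites.

If $J$ has no low site, then \eqref{eq:cell} follows from \eqref{eq:nolow}. Otherwise, let $a\le b$ be its first and last low sites. The bound \eqref{eq:nolow} applies to both components of $J\setminus[a,b]$. The net flow into $(a,b)$ is at most $u(a)+u(b)\le2\log^2n$. Therefore
\begin{equation}\label{eq:split}
h(J)\le(\rs+\e)\,\big|J\setminus[a,b]\big|+\min\big\{\eta((a,b)),\,b-a\big\}+O(\sqrt n).
\end{equation}
If $\sup_\Delta\psi\le\rs+4\e$, then \eqref{eq:cell} follows from \eqref{eq:split} and \eqref{eq:eta}.

Suppose instead that $\sup_\Delta\psi>\rs+4\e$. Then $\inf_\Delta q+s\inf_\Delta f>\rs+3\e$. So on $J$ the input dominates an i.i.d.\ sequence $(\eta'(x))_{x\in\Z}$ with mean larger than $\rs+3\e$. This sequence has unbounded support, because $s\min f>0$.

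Call $z$ a \emph{seed} if $\eta'(z)\ge M$ and
\[
\eta'\big((a',b')\setminus\{z\}\big)\ge(\rs+2\e)(b'-a')\qquad\text{for all }a'<z-m,\ b'>z+m.
\]
The two conditions are independent. By the strong law of large numbers, the second has positive probability for large $m$. Hence seeds have positive density for all large $m$ and all $M$.

Split $J$ into $\lceil1/\e\rceil$ parts of equal length, up to rounding. By the ergodic theorem, with probability tending to one each part contains a seed at distance more than $m$ from its ends. Such a site satisfies the hypotheses of Lemma \ref{lem:seed}. Choose one site satisfying these hypotheses in each part, as a function of $\eta$. Except with conditional probability at most $\lceil1/\e\rceil(Ce^{-cm}+\alpha(m,M))$, none of the chosen sites lies in $[a,b]$. In that case $b-a\le2\e|J|+O(1)$, and \eqref{eq:split} gives \eqref{eq:cell}. The exceptional probability can be made arbitrarily small by choosing first $m$ and then $M$.
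\end{proof}

\subsection{The outflow}

The numbers of particles lost at the left and right ends are $g_0(u)$ and $-g_n(u)$. We bound them by constructing a stabilizing odometer.

\begin{prop}\label{pr:out}
For each $\delta>0$, w.h.p.\ $g_0(u)\le nw'(0)+\delta n$ and $g_n(u)\ge nw'(1)-\delta n$.
\end{prop}

\begin{proof}
By reflection it suffices to prove the first bound, and we may do so with $3\delta$ in place of $\delta$. Choose $k$ with $\E X_k>(\rs-\delta/4)k$. Consider the $k$-greedy $\eta$-path from $(0,\lceil nw'(0)+2\delta n\rceil)$. By \eqref{eq:greedy}, \eqref{eq:w}, \eqref{eq:eta} and the law of large numbers for $\Gamma_i$, w.h.p.\ its slopes satisfy
\[
g_x\ge\gamma_x:=\lfloor nw'(x/n)+\delta n\rfloor,\qquad0\le x\le n.
\]
Since $w\ge0$, we have $\sum_{y<x}\gamma_y\ge\delta nx/2$ for $x\le n+1$ and large $n$. Let $Z$ be the BLP with migration $\gamma$. By Lemma \ref{lem:lln} and \eqref{eq:good}, w.h.p.
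\[
Z_x\ge\delta nx/4>\max_{y\in V}T_y,\qquad 1\le x\le n+1.
\]

Put $\ell_x=r_{x-1}+g_{x-1}$. We show by induction that $\ell_x\ge Z_x$ for $x\le n+1$. For $x=1$ this says that $g_0\ge\gamma_0$. Suppose that $\ell_x\ge Z_x$ for some $x\le n$. Then $\ell_x>T_x\ge L_x(T_x)$, so $v_x>T_x$. Thus $v_x$ lies in the part of the equilibrium stack that agrees with the real one. It follows that $r_x\ge S_x(Z_x)$ and $\ell_{x+1}\ge Z_{x+1}$.

Consequently $v=(v_x)_{x\in V}$, extended by zero, is an odometer for the real stacks. Its slopes are $g_x$ for $x<n$, and $g_n(v)=-r_n\le g_n$ because $\ell_{n+1}\ge0$. By \eqref{eq:balance} and \eqref{eq:path}, $v$ is stabilizing. Lemma \ref{lem:lap} now gives
\[
g_0(u)=L_1(u(1))\le L_1(v_1)=g_0\le nw'(0)+3\delta n.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}

Fix $\delta>0$. We have $h(V)=|\eta|+g_n(u)-g_0(u)$ and $w'(0)-w'(1)=\int_0^1\psi-\rs$. So Proposition \ref{pr:out} and \eqref{eq:eta} give $h(V)\ge\rs n-3\delta n$ w.h.p. Applying Proposition \ref{pr:upper} to the two components of $V\setminus I$ yields $h(I)\ge\rs|I|-5\delta n$ for every interval $I$. Together with Proposition \ref{pr:upper}, this proves part (i).

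For part (ii), combine \eqref{eq:balance}, \eqref{eq:eta} and Propositions \ref{pr:upper} and \ref{pr:out}. W.h.p., for all $0\le x\le n$,
\[
g_x(u)=g_n(u)+\eta((x,n])-h((x,n])\ge nw'(1)+n\int_{x/n}^1(\psi-\rs)-3\delta n=nw'(x/n)-3\delta n.
\]
Take $\delta=c_0/12$ and $\gamma_x=\lfloor nw'(x/n)-3\delta n\rfloor$. By \eqref{eq:w}, $\sum_{y<x}\gamma_y\ge c_0nx/2$ for $x\le(n+1)/2$ and large $n$. Lemma \ref{lem:lln} and \eqref{eq:comp} show that w.h.p.\ $L_x(u(x))\ge c_0nx/4$ for all these $x$. The second bound in (ii) follows by applying this to the reflected input, which is also supercritical. \qed

\appendix
\section{Two elementary estimates}

\begin{proof}[Proof of Lemma \ref{lem:lln}]
Stop the process $M_x=Z_x-m_x$ at the first $x$ with $|M_x|>\delta nx/2$. Before that time $0\le Z_x\le(A+\delta)nx$. So the stopped process is a martingale with $M_1=0$, and its increment from $x$ to $x+1$ has conditional variance at most $2(A+\delta)nx$.

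The H\'ajek--R\'enyi inequality for martingales \cite{Chow} states that if $M_1=0$ and $b_x>0$ is nondecreasing, then
\[
\P\Big(\max_{x\le n'}|M_x|/b_x\ge1\Big)\le\sum_{x=2}^{n'}\frac{\E(M_x-M_{x-1})^2}{b_x^2}.
\]
With $b_x=\delta nx/2$, the right side is $O(n^{-1}\log n)$. Since $b_x\le m_x/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:parity}]
Let $U_x=\Phi^\xi(1)+\dots+\Phi^\xi(x)\bmod2$. The map from $\Phi^\xi\bmod2$ to $U$ is a bijection of $\{0,1\}^V$. Reveal $U_n$ first and then the other coordinates one at a time. By Jensen's inequality, the distance of the law of $U$ from uniform is at most
\begin{equation}\label{eq:chain}
\big|\E(-1)^{U_n}\big|+\sum_{x=1}^{n-1}\E\,\Big|\E\big[(-1)^{U_x}\,\big|\,U_y,\ y\ne x\big]\Big| .
\end{equation}

The variable $U_n$ is the parity of the total number of steps. For one walk, this parity is determined by its starting point and its exit point. Hence $\E(-1)^{U_n}=\kappa_n^k$, where
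\[
\kappa_n=\sum_{x\in V}p_n(x)(-1)^x\Big(1-\frac{x}{n+1}+(-1)^{n+1}\frac{x}{n+1}\Big).
\]
Pairing consecutive terms and using the uniform continuity of $f$ shows that $\kappa_n\to0$.

Now fix $x<n$. In each walk, replace every maximal run $x,x+1,x,\dots,x+1,x$ by the single site $x$. The original walk is recovered by inserting some number $j\ge0$ of loops $x\to x+1\to x$ at each visit of the reduced walk to $x$. Every choice of these numbers gives a different walk, and each loop multiplies its probability by $1/4$. So, given the reduced walks, the numbers of loops are independent with $\P(j)=\frac34\,4^{-j}$. In particular $\E(-1)^j=3/5$.

A loop adds one to both $\Phi^\xi(x)$ and $\Phi^\xi(x+1)$. It therefore flips $U_x$ and leaves every other $U_y$ unchanged. It follows that the $x$-th term of the sum in \eqref{eq:chain} is at most $\E(3/5)^{\nu_x}$, where $\nu_x$ is the number of walks that visit $x$.

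A walk started at $y$ visits $x$ with probability at least $\min\{y,n+1-y\}/(n+1)$. So each walk visits $x$ with probability at least some $c=c(f)>0$. The sum in \eqref{eq:chain} is thus at most $n(1-2c/5)^{\e n}$, which tends to zero.
\end{proof}

\end{document}
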